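\documentclass[11pt,a4paper]{article}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\one}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

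\title{Beyond P\'olya's Conjecture: Sharp Two-Term Bounds and Asymptotic
Optimality of the Disk among Convex Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, through the second term, the best bounds for an individual
Dirichlet or Neumann eigenvalue of a convex planar domain in terms of its
area. As $k\to\infty$,
\[
 \inf_{\Omega\text{ convex}}|\Omega|\lambda_k
   =4\pi\bigl(k+\sqrt k+o(\sqrt k)\bigr),\qquad
 \sup_{\Omega\text{ convex}}|\Omega|\mu_k
   =4\pi\bigl(k-\sqrt k+o(\sqrt k)\bigr),
\]
and in both problems the optimal domains converge to a disk. This answers,
for convex planar domains, a question that goes back to Antunes and Freitas.
The proof has two parts. First, we show that periodic billiard trajectories
have measure zero in every bounded convex planar domain, however rough its
boundary. We reduce this to the recently proved smooth case of Ivrii's
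conjecture by a regularity theorem for the curvature. Second, we show that
the boundary monodromy of Tang and Wang follows the billiard map at high
energy, even when the convex domain varies with the energy. Together these
results give P\'olya's inequalities with the second Weyl term added, up to a
factor $1-\varepsilon$ in that term, for all convex domains whose inradius
exceeds a fixed number of wavelengths. The thresholds are not effective, and
P\'olya's conjecture for arbitrary domains is not settled here.
\end{abstract}

\section{Introduction}\label{sec:intro}

Let $\Omega\subset\R^2$ be a bounded convex domain with area $V=|\Omega|$,
perimeter $P$ and inradius $r$. Denote its Dirichlet and Neumann eigenvalues
by
\[
 0<\lambda_1\leq\lambda_2\leq\cdots,\qquad 0=\mu_0<\mu_1\leq\mu_2\leq\cdots,
\]
and put $N^D(\lambda)=\#\{j\geq1:\lambda_j\leq\lambda\}$ and
$N^N(\lambda)=\#\{j\geq0:\mu_j<\lambda\}$. Both sequences are asymptotic to
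the Weyl term $W_k=4\pi k/V$, and P\'olya~\cite{Polya} conjectured that
\begin{equation}\label{eq:polya}
 \mu_k\leq W_k\leq\lambda_k .
\end{equation}
On arbitrary open sets the Li--Yau inequality~\cite{LiYau} gives
$\lambda_k\geq W_k/2$, and Wang and Xie~\cite{WangXie} raised the coefficient
to $0.538\ldots$. On simply connected planar domains, \eqref{eq:polya} has now
been proved by Tang and Wang~\cite{TWD,TWN}.

Behind all these estimates lies an extremal problem: to find the best bound
for the $k$-th eigenvalue at fixed area, and the domains that attain it.
P\'olya's inequality gives the leading term of the optimal value. It says
nothing about the optimal shape, because all domains share that term.
Antunes and Freitas~\cite{AF} proved that the rectangles of given area
minimizing $\lambda_k$ tend to a square. Their work led to the question
whether optimizers in larger classes tend to a disk. For convex domains the
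answer was known only after averaging over the spectrum~\cite{Larson,FL26}.
We prove that
\begin{equation}\label{eq:main}
 \inf_{\Omega\text{ convex}}V\lambda_k=4\pi\bigl(k+\sqrt k+o(\sqrt k)\bigr),
 \qquad
 \sup_{\Omega\text{ convex}}V\mu_k=4\pi\bigl(k-\sqrt k+o(\sqrt k)\bigr),
\end{equation}
and that the optimizers converge to a disk (Theorem~\ref{thm:optimal}).

The two-term Weyl law~\cite{Ivrii} suggests \eqref{eq:main}, but it concerns
one fixed smooth domain whose periodic billiard trajectories have measure
zero. Ivrii's conjecture, that the last condition always holds, was recently
proved for smooth planar domains~\cite{IvriiPlane}. Two obstacles remain.
A limit of optimizers is only known to be convex, and the optimizers change
with $k$, possibly at the scale of the wavelength.

Our first contribution removes the first obstacle. Theorem~\ref{thm:periodic}
states that periodic trajectories have measure zero in \emph{every} bounded
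convex planar domain. This does not follow from the smooth case by
approximation, since a convex curve need not agree with any $C^3$ curve on a
set of positive length. We regard the closing of trajectories as a functional
equation on a set of positive measure. It forces the curvature to have
approximate derivatives of all orders, whose Taylor series converge. The
resulting analytic mirrors contradict the smooth theorem.

Our second contribution is uniformity in the domain. For each
$\varepsilon>0$ we obtain
\begin{equation}\label{eq:two-term}
 N^D(\lambda)\leq\frac{V\lambda}{4\pi}-(1-\varepsilon)\frac{P\sqrt\lambda}{4\pi},
 \qquad
 N^N(\lambda)\geq\frac{V\lambda}{4\pi}+(1-\varepsilon)\frac{P\sqrt\lambda}{4\pi}
\end{equation}
on all convex domains with $r\sqrt\lambda\geq C_\varepsilon$
(Theorem~\ref{thm:counting}). In the work of Tang--Wang and
Baur~\cite{Baur}, the Weyl remainder is controlled by the sum of the
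eigenphases of a unitary operator. We identify the classical limit of this
operator as a return map of the billiard, using only the monotonicity of the
tangent angle. Since periodic trajectories are negligible, the phases
equidistribute, and their mean value produces the perimeter term.

Section~\ref{sec:prelim} states the results quoted from these recent papers
and proves a lemma on functional equations. Section~\ref{sec:periodic} treats
periodic trajectories, and Section~\ref{sec:transport} the classical limit of
the monodromy. The eigenvalue bounds are proved in Section~\ref{sec:bounds}
and compared with earlier work in Section~\ref{sec:comparison}.
Section~\ref{sec:conclusions} lists open questions.

\section{Preliminaries}\label{sec:prelim}

\subsection{The phase identities}

We identify $\R^2$ with $\C$. Let $\Omega$ be bounded and convex with
$C^\infty$ boundary, and let $\gamma:\R\to\partial\Omega$ be a $P$-periodic
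counterclockwise parametrization by arclength. On $\ell^2(\mathbb N_0)$ define
\[
 Se_0=\beta e_1,\qquad Se_n=e_{n+1}\quad(n\geq1),
\]
with $\beta=1$ for the Dirichlet problem and $\beta=\sqrt2$ for the Neumann
problem. Put $h=\lambda^{-1/2}$. The \emph{boundary transport} is the unitary
evolution
\begin{equation}\label{eq:transport}
 v'(s)=-\frac{\ii}{2h}\Bigl(\gamma'(s)S^*+\overline{\gamma'(s)}\,S\Bigr)v(s).
\end{equation}
Let $U$ be the adjoint of its monodromy, so that $v(nP)=U^{-n}v(0)$. This
operator is unchanged when $\Omega$ is translated.

\begin{theorem}[Tang--Wang, Baur]\label{thm:phases}
Suppose that $\lambda>0$ is not an eigenvalue of the problem considered. Then
$U-I$ is compact. If $e^{\ii\theta_m}$, $0<\theta_m<2\pi$, are the eigenvalues
of $U$ other than $1$, repeated according to multiplicity, then, respectively,
\[
 N^D(\lambda)=\frac{V\lambda}{4\pi}-\frac1{2\pi}\sum_m\theta_m,
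 \qquad
 N^N(\lambda)\geq\frac{V\lambda}{4\pi}+\frac1{2\pi}\sum_m(2\pi-\theta_m).
\]
\end{theorem}

The Dirichlet transport was introduced in~\cite{TWD}, and the identity is the
exact Weyl formula of~\cite[(1.6)]{Baur}. The Neumann statement is the
inequality $M(E)\leq\mathfrak n(E)$ in the proof
of~\cite[Proposition~2.1]{TWN}, whose hypotheses are verified in that paper
for smooth Jordan domains.

\subsection{Lines and billiards}

An oriented line $\ell=(p,\theta)$ has direction $e^{\ii\theta}$ and is the
zero set of
\[
 p_\ell(a)=p-\im(ae^{-\ii\theta}),\qquad a\in\C .
\]
The function $p_\ell$ is positive to the right of $\ell$. Lines carry the
measure $\dd\ell=\dd p\,\dd\theta$. By Cauchy's formula, the lines meeting a
bounded convex domain $K$ have total measure twice the perimeter of $K$. The
billiard map $\cB$ reflects such a line at the point where it leaves $K$. If
$s$ is the arclength parameter of that point and $\alpha$ is the tangent angle
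there, then $\dd\ell=|\sin(\theta-\alpha)|\,\dd s\,\dd\theta$. Consequently
$\cB$ is defined almost everywhere and preserves the measure, and almost every
orbit avoids any given boundary set of zero length.

\begin{theorem}[Ivrii's conjecture in the plane, \cite{IvriiPlane}]
\label{thm:smooth}
In a bounded planar domain with $C^\infty$ boundary, the periodic billiard
trajectories form a set of measure zero.
\end{theorem}

\subsection{A regularity lemma for functional equations}

We use two standard facts~\cite[\S3.1]{Federer}. A measurable function is
approximately differentiable almost everywhere on a set if and only if, up to
a null set, that set is a countable union of measurable sets on each of which
the function agrees with a Lipschitz function, or equivalently with a $C^1$
function. If two such functions agree on a measurable set, so do their
approximate differentials, almost everywhere on that set.

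The next lemma uses the device of integrating a functional equation along a
fibre; see J\'arai~\cite{Jarai}. Here the data are only once differentiable,
and the equation holds on a set that may have no interior.

\begin{lemma}[Regularity from pairwise transversality]\label{lem:web}
Let $E\subset\R^2$ be measurable. Let $s_1,\dots,s_m:E\to\R$ and
$u:E\to\R^d$ be approximately differentiable almost everywhere, with
$\dd s_1,\dots,\dd s_m$ nonzero and pairwise independent. Suppose that
measurable functions $g_l$ of one variable and a $C^1$ function $F$ satisfy
\[
 F(u,g_1\circ s_1,\dots,g_m\circ s_m)=0\quad\text{on }E,
\]
and that $\partial F/\partial g_l\neq0$ at these points for every $l$. Then,
for almost every $z\in E$, each $g_l$ is approximately differentiable at
$s_l(z)$.
\end{lemma}

\begin{proof}
By exhaustion, it is enough to assume $|E|>0$ and to obtain the conclusion on
a subset of positive measure.

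\medskip\noindent\emph{Step 1: localization.}
After shrinking $E$, we may assume that it is compact, that $s_l$ and $u$ are
restrictions of $C^1$ maps, and that each $g_l\circ s_l$ is continuous on $E$.
Choose a density point of $E$ at which the $\dd s_l$ are nonzero and pairwise
independent, and let $c_l\neq0$ be the value of $\partial F/\partial g_l$
there. Dilate the disk of radius $3\rho$ about this point onto $B_3$, change
each $s_l$ affinely, and subtract a constant from each $g_l$.

Below, $o(1)$ refers to $\rho\to0$ and is uniform in all other parameters.
We have $|B_3\setminus E|=o(1)$ and $|g_l|\leq1$ on $s_l(E\cap B_3)$. Also
$s_l\to L_l$ in $C^1(B_3)$, where the $L_l$ are pairwise independent linear
forms of norm one. For $z,z'\in E\cap B_3$, the increments
$\delta_l=g_l(s_l(z'))-g_l(s_l(z))$ satisfy
\begin{equation}\label{eq:increments}
 \Bigl|\sum_lc_l\delta_l\Bigr|\leq o(1)\sum_l|\delta_l|+|z-z'| .
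\end{equation}

\medskip\noindent\emph{Step 2: good fibres.}
Let $z_l(x,y)$ be the point with $s_l=x$ whose coordinate along $\ker L_l$ is
$y$. As the $L_l$ are nonparallel unit forms, there is $c>0$ such that, for
small $\rho$,
\[
 |s_n(z_l(x,y))|<1\qquad(n\neq l,\ |x|\leq1,\ |y|\leq c).
\]
Let $A_l$ be the set of $x\in[-1,1]$ for which
$|\{y\in[-c,c]:z_l(x,y)\notin E\}|\leq\varepsilon$. By Fubini's theorem we can
choose $\varepsilon=o(1)$ so that $|[-1,1]\setminus A_l|\leq\varepsilon$.

For $\tau>0$, let $M=M(\tau)<\infty$ be the least constant such that
\[
 |g_l(x')-g_l(x)|\leq M(|x'-x|+\tau)\qquad(x,x'\in A_l,\ 1\leq l\leq m).
\]
Truncating $\inf_{a\in A_l}(g_l(a)+M|x-a|)$ gives an $M$-Lipschitz function
$f_l:\R\to[-1,1]$ with $|g_l-f_l|\leq M\tau$ on $A_l$. Put
$b_l=(g_l-f_l)\one_{A_l}$, so that $|b_l|\leq\min\{M\tau,2\}$.

\medskip\noindent\emph{Step 3: averaging.}
Fix $l$ and $x,x'\in A_l$. Write $d=|x'-x|+\tau$ and $t_n=s_n\circ z_l$ for
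$n\neq l$. The derivatives $\partial_xt_n$ and $\partial_yt_n$ converge
uniformly to constants, the second of which is nonzero. Outside a set of $y$
of measure $o(1)$, both $z_l(x,y)$ and $z_l(x',y)$ lie in $E$, and both
$t_n(x,y)$ and $t_n(x',y)$ lie in $A_n$. For these $y$ we apply
\eqref{eq:increments}. For all $y$, the increments of $(f_n+b_n)\circ t_n$ are
$O(Md)$. Integration in $y$ therefore gives
\[
 2c\,c_l\bigl(g_l(x')-g_l(x)\bigr)
 =-\sum_{n\neq l}c_n\int_{-c}^c\Bigl[(f_n+b_n)(t_n(\cdot,y))\Bigr]_x^{x'}\dd y
  +o(1)Md+O(d).
\]

There is a constant $a_n$ with
$\partial_x(f_n\circ t_n)=a_n\partial_y(f_n\circ t_n)+o(1)M$ almost
everywhere. Since $|f_n|\leq1$, the contribution of $f_n$ is $O(d)+o(1)Md$.
For $b_n$, substitute $t=t_n$ in each of the two integrals. Both Jacobians
equal the same constant up to $o(1)$, and the endpoints differ by $O(d)$. The
contribution of $b_n$ is thus $O(d)+o(1)M\tau$.

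We conclude that $M\leq C+o(1)M$. For a fixed small $\rho$ this bounds
$M(\tau)$ independently of $\tau$, so each $g_l$ is Lipschitz on $A_l$. It is
therefore approximately differentiable almost everywhere on $A_l$. The points
$z\in E\cap B_{1/2}$ with $s_l(z)\in A_l$ for all $l$ have positive measure,
and preimages of null sets under the $s_l$ are null. The lemma follows.
\end{proof}

\section{Periodic Trajectories in Convex Billiards}\label{sec:periodic}

\begin{theorem}[Ivrii's conjecture for convex curves]\label{thm:periodic}
In every bounded convex domain $K\subset\R^2$, the periodic points of the
billiard map have measure zero.
\end{theorem}

\subsection{Jets and conjugate vertices}

Parametrize $\partial K$ by arclength. Then $\gamma'=e^{\ii\alpha}$ with
$\alpha$ nondecreasing, and the curvature $\kappa=\alpha'\geq0$ exists almost
everywhere. Put $\kappa^{(0)}=\kappa$, and let $\kappa^{(n+1)}(s)$ be the
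approximate derivative of $\kappa^{(n)}$ at $s$, wherever it exists. Define
the measurable sets
\begin{align*}
 \cG&=\{s:\kappa^{(n)}(s)\text{ exists for all }n\},\\
 \cA&=\Bigl\{s\in\cG:\sum_n\kappa^{(n)}(s)t^n/n!
          \text{ has positive radius of convergence}\Bigr\}.
\end{align*}
We do not assert that this series approximates $\kappa$ near $s$. Almost every
point of $\{\kappa=0\}$ lies in $\cA$, because all $\kappa^{(n)}$ vanish
there.

For a line $z$ meeting $K$, let $x_l=\gamma(s_l)$ be the exit point of
$\cB^lz$, $l\in\Z$. Write $\alpha_l=\alpha(s_l)$,
$\kappa_l^{(n)}=\kappa^{(n)}(s_l)$ and
\[
 x_{l+1}-x_l=t_le^{\ii\vartheta_l},\qquad
 \sigma_l=\sin(\vartheta_l-\alpha_l)=\sin(\alpha_l-\vartheta_{l-1})>0 .
\]
For almost every $z$, the function $\alpha$ is differentiable at every $s_l$.
All intersections are transversal, so the $s_l$ are then differentiable at
$z$. Differentiating the reflection law gives the usual mirror equation for
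the forms $\omega_l=(-1)^l\sigma_l\,\dd s_l$:
\begin{equation}\label{eq:mirror}
 \frac{\omega_{l+1}-\omega_l}{t_l}-\frac{\omega_l-\omega_{l-1}}{t_{l-1}}
 =-\frac{2\kappa_l}{\sigma_l}\,\omega_l .
\end{equation}
The Wronskian $\omega_l\wedge\omega_{l+1}/t_l$ does not depend on $l$. It is
nonzero, because $z$ is the line through $x_{-1}$ and $x_0$.

We call $i$ and $j$ \emph{conjugate} at $z$, and write $i\sim j$, if
$\dd s_i\wedge\dd s_j=0$. This is an equivalence relation. Let
$l\mapsto\Delta_{il}$ be the scalar solution of \eqref{eq:mirror} with
$\Delta_{ii}=0$ and $\Delta_{i,i+1}=t_i$. Then $i\sim j$ exactly when
$\Delta_{ij}=0$, and variation of constants gives
\begin{equation}\label{eq:dDelta}
 \frac{\partial\Delta_{ij}}{\partial\kappa_l}
 =-\frac2{\sigma_l}\Delta_{il}\Delta_{lj},\qquad i<l<j .
\end{equation}

A \emph{jet expression} is a real-analytic function of finitely many of the
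quantities $x_l,\alpha_l,\kappa_l^{(n)}$. Almost everywhere on the set where
the right-hand sides exist, the approximate differentials satisfy
\begin{equation}\label{eq:jets}
 \dd x_l=e^{\ii\alpha_l}\dd s_l,\qquad
 \dd\alpha_l=\kappa_l\,\dd s_l,\qquad
 \dd\kappa_l^{(n)}=\kappa_l^{(n+1)}\dd s_l .
\end{equation}
Moreover, \eqref{eq:mirror} expresses $\dd s_l$ through $\dd s_i$ and
$\dd s_{i+1}$, with jet expressions as coefficients. These are the same rules
as for smooth mirrors.

If $s_l(z)\in\cG$, Borel's lemma provides a smooth arc through $x_l$ with
tangent angle $\alpha_l$ and curvature derivatives $\kappa_l^{(n)}$ at that
point. We call such arcs a \emph{model} at $z$, and we choose the analytic arc
whenever $s_l(z)\in\cA$. Repeated differentiation gives the following
principle.

\begin{itemize}
\item[(P)] Suppose that a jet expression in the vertices $i,\dots,j$ vanishes
on a measurable set $E$ on which $s_i,\dots,s_j\in\cG$. Then, for almost every
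$z\in E$, the same expression formed with a model at $z$ vanishes to infinite
order at the given trajectory.
\end{itemize}

Indeed, its derivatives with respect to $s_i$ and $s_{i+1}$ are jet
expressions, and by induction each of them vanishes almost everywhere on $E$.

\subsection{The mirrors between two conjugate vertices}

\begin{lemma}[Intermediate vertices]\label{lem:interior}
Let $i<j$, and let $I$ be a nonempty set of integers in $(i,j)$. Suppose that,
on a measurable set $E$, we have $i\sim j$ and no two elements of
$I\cup\{i\}$ are conjugate.
\begin{enumerate}
\item[(a)] If $s_l\in\cG$ on $E$ for all $l\in(i,j)\setminus I$, then
$s_l\in\cG$ almost everywhere on $E$ for $l\in I$.
\item[(b)] If $s_i,\dots,s_j\in\cG$ on $E$, and $s_l\in\cA$ on $E$ for all
$l\in(i,j)\setminus I$, then $s_l\in\cA$ almost everywhere on $E$ for
$l\in I$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\Delta=\Delta_{ij}$ and $J_l=(-1)^l\Delta_{il}/\sigma_l$. For
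$l\in I$, both $J_l$ and $\partial\Delta/\partial\kappa_l$ are nonzero on $E$,
by the hypothesis and \eqref{eq:dDelta}.

(a) Let $Y$ be the tangent vector with $\omega_i(Y)=0$ and
$\omega_{i+1}(Y)=t_i$. Then $\dd s_l(Y)=J_l$, and
$\dd x_i(Y)=\dd x_j(Y)=0$ on $E$. We claim that for every $n\geq0$ the
quantities $\kappa_l^{(n)}$, $l\in I$, exist almost everywhere on $E$ and
satisfy an equation $F_n=0$. Here $F_n$ is a jet expression in $x_i$, $x_j$
and $x_l,\alpha_l,\kappa_l,\dots,\kappa_l^{(n)}$ for $i<l<j$, and
\[
 \frac{\partial F_n}{\partial\kappa_l^{(n)}}
 =J_l^{\,n}\frac{\partial\Delta}{\partial\kappa_l}\neq0\qquad(l\in I).
\]
For $n=0$, take $F_0=\Delta$. Assume the claim for $n$. All arguments of $F_n$
other than $\kappa_l^{(n)}$, $l\in I$, are approximately differentiable almost
everywhere on $E$. Lemma~\ref{lem:web} shows that $\kappa_l^{(n+1)}$ exists
almost everywhere on $E$ for $l\in I$. We may therefore differentiate $F_n=0$
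along $Y$ by \eqref{eq:jets}, which gives $F_{n+1}=0$ with the stated leading
coefficients.

(b) Take a model at a point $z$ to which (P) applies. Use $(s_i,s_{i+1})$ as
coordinates, with partial derivatives $\partial_1,\partial_2$, and replace all
functions by their Taylor series. With $m=|I|$, we have
\[
 \partial_1^a\partial_2^{m-1-a}\Delta=0,\qquad 0\leq a\leq m-1 .
\]
The left-hand sides are jet expressions. Their Jacobian with respect to
$(\kappa_l^{(m-1)})_{l\in I}$ has entries
\[
 \frac{\partial\Delta}{\partial\kappa_l}\,
 (\partial_1s_l)^a(\partial_2s_l)^{m-1-a}.
\]
Up to nonzero column factors this is a homogeneous Vandermonde matrix, and it
is invertible because the $\dd s_l$ are pairwise independent. By the implicit
function theorem, each $\kappa_l^{(m-1)}$, $l\in I$, is an analytic function
of the lower-order data at the vertices in $I$ and of finitely many data at
the other vertices.

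Now keep $s_i$ fixed. The series $\partial_2s_j$ is a multiple of $\Delta$, so
$s_j$ is constant, and so are all data at $i$ and $j$. The data at a vertex
$l\in(i,j)\setminus I$ are analytic functions of $s_l$. By \eqref{eq:mirror}
and \eqref{eq:jets}, the formal series
\[
 (s_l)_{i<l<j},\qquad
 \bigl(x_l,\alpha_l,(\kappa_l^{(n)})_{0\leq n\leq m-2}\bigr)_{l\in I}
\]
therefore solve a closed analytic system of ordinary differential equations
in $s_{i+1}$, written in normal form. By Cauchy's theorem they converge. For
$l\in I$ we have $\partial_2s_l\neq0$, so $\alpha_l$ is a convergent series in
$s_l$. This means that $s_l(z)\in\cA$.
\end{proof}

\subsection{The first vertex of a conjugate pair}

Lemma~\ref{lem:web} cannot separate two conjugate vertices. We treat them by
a dichotomy from geometrical optics. Either the points imaged sharply by the
intermediate mirrors lie on a curve, which determines the boundary near
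$x_i$, or all points are imaged sharply. In the second case Maxwell's theorem
on absolute instruments~\cite[\S4.2]{BornWolf} makes the imaging an isometry,
and convexity forces the curvature to vanish.

\begin{lemma}[End vertices]\label{lem:ends}
Suppose that $i<j$ are conjugate on a measurable set $E$. If $s_l\in\cG$ on
$E$ for all $i<l<j$, then $s_i\in\cG$ almost everywhere on $E$. The same holds
with $\cA$ in place of $\cG$.
\end{lemma}

\begin{proof}
Again it suffices to assume $|E|>0$ and to prove the conclusion on a subset of
positive measure.

Take a model of the intermediate mirrors at $z\in E$. For $(x,\vartheta)$
near $(x_i,\vartheta_i)$, follow the ray that leaves the point $x\in\R^2$ in
the direction $e^{\ii\vartheta}$ through these mirrors. Varying $\vartheta$
displaces the last ray in its normal direction by an amount that is an affine
function along the ray. Let $y(x,\vartheta)$ be the point where this function
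vanishes. At $(x_i,\vartheta_i)$ the function is not identically zero, and it
vanishes at $x_j$. Hence $y$ is smooth and $y(x_i,\vartheta_i)=x_j$.

Each derivative $y_{a,n}=\partial_x^a\partial_\vartheta^ny(x_i,\vartheta_i)$
is a jet expression in $x_i$ and the data at the intermediate vertices. It
thus defines a function on $E$, and \eqref{eq:jets} gives
\begin{equation}\label{eq:dy}
 \dd y_{a,n}=(D_xy_{a,n})e^{\ii\alpha_i}\,\dd s_i+y_{a,n+1}\,\dd\vartheta_i
\end{equation}
almost everywhere on $E$. The forms $\dd s_i$ and $\dd\vartheta_i$ are
independent. Since $y_{0,0}=x_j$ and $i\sim j$, we get $y_{0,1}=0$. Likewise,
if $y_{a,n}=0$ almost everywhere on $E$, then so is $y_{a,n+1}$.

\medskip\noindent\emph{Case 1: some $y_{a,1}$ is nonzero on a set of positive
measure.}
Choose such an $a$ with $|a|$ minimal. Then $|a|\geq1$, and some scalar
component $g$ of some $y_{a',1}$ with $|a'|=|a|-1$ satisfies $g=0$ and
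$\nabla_xg\neq0$ on a set $E'\subset E$ of positive measure. By
\eqref{eq:dy}, $e^{\ii\alpha_i}$ is orthogonal to $\nabla_xg$. After shrinking
$E'$, the angle $\alpha_i$ is therefore a jet expression in $x_i$ and the
intermediate data.

Differentiation shows that the same is true of $\kappa_i$. By
Lemma~\ref{lem:web} with $m=1$, the derivative $\kappa_i^{(1)}$ exists almost
everywhere on $E'$, and it is again such an expression. Induction gives
$s_i\in\cG$ almost everywhere on $E'$.

If the intermediate vertices lie in $\cA$, the function $g(x,\vartheta)$ of
the model is analytic. By (P), the model arc at $x_i$ has contact of infinite
order with the regular analytic curve $\{x:g(x,\vartheta_i)=0\}$. Hence
$s_i\in\cA$.

\medskip\noindent\emph{Case 2: all $y_{a,1}$ vanish almost everywhere on $E$.}
For almost every $z$, the Taylor series of $y$ is then independent of
$\vartheta$. Put $v=e^{\ii\vartheta}$. Let $w$ be the direction of the last
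ray, and let $L(x,\vartheta)$ be the length of the broken ray from $x$ to $y$.
The first variation formula reads $\dd L=w\cdot\dd y-v\cdot\dd x$, so the
Taylor series of $L$ is also independent of $\vartheta$. Moving $x$ in the
direction $v$ does not change the last ray. Therefore
\[
 (D_xy)v=(1+\nabla_xL\cdot v)\,w,\qquad
 |(D_xy)v|^2=(1+\nabla_xL\cdot v)^2 .
\]
Each Taylor coefficient in $x$ of the second identity is an identity between
trigonometric polynomials in $\vartheta$. Its first harmonics give
$\nabla_xL=0$, and then $(D_xy)^{T}D_xy=I$, both as formal series.
Differentiating the last relation gives $D_x^2y=0$. Thus, almost everywhere on
$E$, the matrix $O=D_xy(x_i,\vartheta_i)$ is orthogonal and satisfies
\[
 \dd O=0,\qquad Oe^{\ii\vartheta_i}=e^{\ii\vartheta_{j-1}} .
\]

Differentiating $x_j=y_{0,0}$ gives $\dd s_j=\pm\dd s_i$ and
$e^{\ii\alpha_j}=\pm Oe^{\ii\alpha_i}$, with the same sign in both. A second
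differentiation, on each of the two sets where the sign is constant, gives
$\kappa_j\nu_j=\kappa_iO\nu_i$, where $\nu_l=\ii e^{\ii\alpha_l}$ is the inner
normal. Taking the scalar product with $e^{\ii\vartheta_{j-1}}$, we obtain
\[
 -\kappa_j\sigma_j=\kappa_i\sigma_i .
\]
Both curvatures are nonnegative, so $\kappa_i=0$. Hence $s_i\in\cA\subset\cG$
almost everywhere on $E$.
\end{proof}

\subsection{Reduction to a smooth billiard}

\begin{proof}[Proof of Theorem~\ref{thm:periodic}]
Suppose that the set $E$ of fixed points of $\cB^q$ has positive measure.
Since $x_{l+q}=x_l$ on $E$, we have $l\sim l+q$ almost everywhere on $E$.

We first show that all vertices lie in $\cG$, almost everywhere on $E$.
Otherwise there is a subset of positive measure on which
$R=\{l:s_l\notin\cG\}$ is a fixed nonempty $q$-periodic set, and on which the
conjugacy relation between indices at distance at most $q$ is fixed. Choose
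conjugate indices $i<j$ in $R$ with $j-i$ minimal. If $I=R\cap(i,j)$ is
nonempty, minimality shows that Lemma~\ref{lem:interior}(a) applies, which
contradicts $I\subset R$. If $I$ is empty, Lemma~\ref{lem:ends} contradicts
$i\in R$. The same argument with $R=\{l:s_l\notin\cA\}$ and
Lemma~\ref{lem:interior}(b) now shows that all vertices lie in $\cA$.

For almost every $z\in E$ we thus have an analytic model. Coinciding vertices
receive the same arc, since the arc depends only on the boundary point. Apply
(P) to $x_q-x_0$ and $x_{q+1}-x_1$. By analyticity, every trajectory of the
model close to that of $z$ is $q$-periodic.

It remains to complete the arcs to a domain. Use polar coordinates about an
interior point of $K$, and choose a smooth radial graph lying strictly outside
$\overline K$. Each model arc is tangent to $\partial K$ and transversal to
the trajectory. In a sufficiently narrow sector around its vertex it is
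therefore a radial graph that lies strictly above the trajectory, except at
the vertex itself. Patch these graphs by a partition of unity, keeping each
model arc unchanged near its vertex. The resulting smooth domain contains the
trajectory of $z$, which touches its boundary only at the vertices and does so
transversally. This domain has an open set of periodic trajectories, contrary
to Theorem~\ref{thm:smooth}.
\end{proof}

\section{The Billiard Map from Boundary Transport}\label{sec:transport}

In this section we consider a sequence of smooth convex curves $\gamma$,
numbers $h\to0$, and solutions $v$ of \eqref{eq:transport} with
$\norm v\to1$. The index of the sequence is suppressed, and no bound on the
curvature is assumed.

Identify $\ell^2(\Z)$ with $L^2(\R/2\pi\Z,\dd\vartheta/2\pi)$ through
$e_n=e^{\ii n\vartheta}$, and let $\Pi$ be the orthogonal projection onto
$\ell^2(\mathbb N_0)$. Define
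\[
 Ze_n=e_{n+1},\qquad Xe_n=hne_n,\qquad
 M(a)=\exp\bigl(-\ii\re(ae^{-\ii\vartheta})/h\bigr)\quad(a\in\C),
\]
the last as a multiplication operator. For a fixed vector $w$, the function
$M(\gamma(s))w$ solves \eqref{eq:transport} with $Z$ in place of $S$. We
therefore put
\[
 \tilde v(s)=M(-\gamma(s))v(s).
\]

A bounded sequence $w$ \emph{concentrates on} the line $\ell=(p,\theta)$ if
\[
 (Z-e^{\ii\theta})w\to0,\qquad
 \one_{\{|X-p|>\delta\}}w\to0\quad\text{for every }\delta>0 .
\]
Sequences concentrating on different oriented lines are asymptotically
orthogonal. After a change of norm $o(1)$, a concentrating sequence consists
of finitely supported vectors and satisfies $(X-p)w\to0$. From
\begin{equation}\label{eq:covariance}
 M(a)^*XM(a)=X-\im(ae^{-\ii\vartheta})
\end{equation}
it follows that $M(a)w$ concentrates on the translate $\ell-a_0$ whenever
$a\to a_0$.

\subsection{Free flight}

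\begin{lemma}[Propagation between reflections]\label{lem:free}
Fix a compact interval $I$, a smooth function $\chi$ on the circle, and
$\delta>0$. Put $Q=\chi(\vartheta)\one_I(X)$. Suppose that
$0\leq s''-s'\leq P$ and
\begin{equation}\label{eq:right}
 p-\im(\gamma(s)e^{-\ii\vartheta})\geq\delta(1+|\gamma(s)|)
 \qquad(p\in I,\ \vartheta\in\operatorname{supp}\chi,\ s'\leq s\leq s'').
\end{equation}
Then $\norm{(1-\Pi)M(\gamma(s'))Q}\to0$ and
\[
 \norm{\tilde v(s'')-\tilde v(s')}\leq2\norm{\tilde v(s')-Q\tilde v(s')}+o(1).
\]
\end{lemma}

\begin{proof}
Let $\norm w\leq2$ and $y(s)=M(\gamma(s))Qw$. Then
\[
 y_n(s)=\sum_{hm\in I}w_m\int\chi(\vartheta)
 e^{\ii(m-n)\vartheta-\ii\re(\gamma(s)e^{-\ii\vartheta})/h}\,
 \frac{\dd\vartheta}{2\pi}.
\]
For $n\leq1$ and small $h$, the derivative of the phase is at least
$c\bigl((1+|\gamma(s)|)/h+|n|\bigr)$, by \eqref{eq:right}. Its higher
derivatives are at most $|\gamma(s)|/h$ in modulus. Repeated integration by
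parts gives
\[
 \Bigl(\sum_{n\leq1}|y_n(s)|^2\Bigr)^{1/2}\leq Ch^2(1+|\gamma(s)|)^{-2}.
\]
This proves the first assertion. It also shows that $\Pi y$ solves
\eqref{eq:transport} up to an error of norm $Ch(1+|\gamma(s)|)^{-2}$. A convex
curve has length at most $2\pi R$ inside a disk of radius $R$, so the integral
of this error is $O(h)$. Duhamel's formula with $w=\tilde v(s')$ and the
unitarity of the evolution give the second assertion.
\end{proof}

\begin{remark}\label{rem:free}
Suppose that $\tilde v(s')$ concentrates on $\ell$ and that
$p_\ell(\gamma)\geq2\delta(1+|\gamma|)$ on $[s',s'']$. Taking cutoffs within
distance $\delta$ of the coordinates of $\ell$, we see that $\tilde v(s'')$
concentrates on $\ell$ as well. The length $s''-s'$ may tend to infinity.
\end{remark}

\subsection{Reflection}

\begin{lemma}[Reflection at a point with a tangent]\label{lem:reflection}
Suppose that near $s=0$ the curves $\gamma$ converge uniformly to a convex arc
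which has a tangent $e^{\ii\alpha_0}$ at the point $a_0=\lim\gamma(0)$. Let
$\ell$ pass through $a_0$ with direction $\theta$, where
$\sigma=\sin(\alpha_0-\theta)>0$, and let $\ell'$ be the line through $a_0$
with direction $\theta'=2\alpha_0-\theta$. If $\tilde v(-\eta)$ concentrates
on $\ell$ for all small $\eta>0$, then $\tilde v(\eta)$ concentrates on
$\ell'$ for all small $\eta>0$.
\end{lemma}

\begin{proof}
We may take $a_0=0$. Write $\gamma'=e^{\ii\alpha}$. By convexity, $\alpha$ is
nondecreasing and $|\alpha-\alpha_0|\leq\varepsilon$ on $[-\eta,\eta]$
eventually, where $\varepsilon=\varepsilon(\eta)\to0$ as $\eta\to0$. Constants
below are independent of $\eta$, and $o(1)$ refers to the sequence with $\eta$
fixed. Put $c=\cos(\theta-\alpha_0)$ and
\[
 H=\tfrac12(e^{-\ii\alpha}S+e^{\ii\alpha}S^*),\qquad
 G=\tfrac1{2\ii}(e^{-\ii\alpha}S-e^{\ii\alpha}S^*).
\]
Then $v'=-\ii Hv/h$, and direct calculation gives
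\begin{equation}\label{eq:algebra}
\begin{gathered}
 H'=\alpha'G,\qquad G'=-\alpha'H,\qquad \ii[H,X]=hG,\\
 H^2+G^2=1+F_1,\qquad \ii[H,G]=F_2,
\end{gathered}
\end{equation}
where $F_1,F_2$ are fixed diagonal operators supported on $e_0,e_1$.

\medskip\noindent\emph{Step 1: the end of the half-line carries no mass.}
Let $m(s)=|v_0(s)|^2+|v_1(s)|^2$. We claim that
\begin{equation}\label{eq:rage}
 \int_{-\eta}^{\eta}m(s)\,\dd s\to0 .
\end{equation}
Each $H(s)$ is conjugate to $(S+S^*)/2$ by a diagonal unitary. The latter is
the Jacobi matrix of the Chebyshev polynomials of the first or second kind,
and it has no eigenvalues. By the RAGE theorem, if $H$ is frozen, the mean of
$m$ over an interval of length $Rh$ is at most $\delta_R\norm v^2$, with
$\delta_R\to0$ as $R\to\infty$. Freezing $H$ on such an interval changes $v$
by at most $CR$ times the oscillation of $\alpha$ there. These oscillations
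have bounded sum, so the integral in \eqref{eq:rage} is at most
$C\delta_R+CR^2h$. This proves the claim.

\medskip\noindent\emph{Step 2: a virial estimate.}
Change $v$ by a solution of norm $o(1)$ so that $v(-\eta)$ is finitely
supported and satisfies
\[
 \norm{(X/\eta-\sigma)v}+\norm{(H-c)v}+\norm{(G+\sigma)v}
 \leq C\varepsilon+o(1)\qquad\text{at }s=-\eta .
\]
This is possible because $p_\ell(\gamma(-\eta))=\sigma\eta+O(\varepsilon\eta)+o(1)$.
By \eqref{eq:algebra}, the Heisenberg derivatives of $H$ and $X$ are
$\alpha'G$ and $G$. Since $\int_{-\eta}^\eta|\alpha'|\leq2\varepsilon$, we have
throughout $[-\eta,\eta]$
\[
 \norm{(H-c)v}\leq C\varepsilon+o(1),\qquad \norm{Xv}\leq C\eta,\qquad
 \norm{Gv}^2=\sigma^2+O(\varepsilon+m)+o(1).
\]
Put $A=\re\ip{Xv}{Gv}$. Then
\[
 \bigl(\norm{Xv}^2\bigr)'=2A,\qquad
 A'=\norm{Gv}^2+h^{-1}\ip{Xv}{F_2v}-\alpha'\re\ip{Xv}{Hv},
\]
and the middle term of $A'$ is $O(m)$. Integrating with the help of
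\eqref{eq:rage}, we obtain
\[
 A(s)=\sigma^2s+O(\varepsilon\eta)+o(1),\qquad
 \norm{Xv(s)}^2=\sigma^2s^2+O(\varepsilon\eta^2)+o(1).
\]

By \eqref{eq:rage} there are times $s_*\leq\eta$ with $s_*\to\eta$ and
$m(s_*)\to0$. At these times
$\norm{(X/\eta-G)v}\leq C\sqrt\varepsilon+o(1)$. Let $u=(G-\sigma)v(s_*)$.
Since $[X,G]=O(h)$, also $\norm{(X/\eta-G)u}\leq C\sqrt\varepsilon+o(1)$. On
the other hand,
\[
 (G+\sigma)u=(c^2-H^2+F_1)v=O(\varepsilon)+o(1).
\]
Adding the two relations gives
$\norm{(X/\eta+\sigma)u}\leq C\sqrt\varepsilon+o(1)$. As $X\geq0$ on
$\ell^2(\mathbb N_0)$, a bound of the same form holds for $\norm u$. Now
$S=e^{\ii\alpha}(H+\ii G)$ and $e^{\ii\alpha_0}(c+\ii\sigma)=e^{\ii\theta'}$.
Hence
\begin{equation}\label{eq:after}
 \norm{(Z-e^{\ii\theta'})v(s_*)}+\norm{(X/\eta-\sigma)v(s_*)}
 \leq C\sqrt\varepsilon+o(1).
\end{equation}

\medskip\noindent\emph{Step 3: removal of the error.}
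Fix a small $\eta_0>0$ and a cutoff $\chi$, equal to one near $\theta'$, such
that eventually $\sin(\vartheta-\alpha(s))\geq\sigma/2$ for
$\vartheta\in\operatorname{supp}\chi$ and $|s|\leq\eta_0$. For $\eta<\eta_0$,
apply Lemma~\ref{lem:free} on $[s_*,\eta_0]$, with the origin moved to
$\gamma(s_*)$ and $I=[\sigma\eta/2,2\sigma\eta]$. By \eqref{eq:after},
\[
 \norm{\tilde v(\eta_0)-\tilde v(s_*)}\leq C\sqrt\varepsilon+o(1).
\]
Furthermore, \eqref{eq:covariance} and \eqref{eq:after} give
$\norm{X\tilde v(s_*)}\leq C\eta+o(1)$ and
$\norm{(Z-e^{\ii\theta'})\tilde v(s_*)}\leq C\sqrt\varepsilon+o(1)$. Pass to
the limit along the sequence, and then let $\eta\to0$. This shows that
$\tilde v(\eta_0)$ concentrates on $(0,\theta')=\ell'$.
\end{proof}

\section{Two-Term Eigenvalue Bounds}\label{sec:bounds}

We place a convex domain of diameter $D$ so that $[0,D]$ is one of its
diameters. Then
\begin{equation}\label{eq:graph}
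 \Omega=\{x+\ii y:0<x<D,\ a(x)<y<b(x)\},
\end{equation}
with $a\leq0$ convex and $b\geq0$ concave. The height $w=\max b-\min a$
satisfies $Dw/2\leq V\leq Dw$. Since $V\leq rP\leq\pi rD$, we also have
$w\leq2\pi r$.

\subsection{The uniform counting inequalities}

\begin{theorem}[P\'olya's inequalities with the second Weyl term]
\label{thm:counting}
For every $\varepsilon\in(0,1)$ there is $C_\varepsilon<\infty$ such that both
inequalities in \eqref{eq:two-term} hold for all bounded convex domains
$\Omega\subset\R^2$ and all $\lambda$ with $r\sqrt\lambda\geq C_\varepsilon$.
\end{theorem}

\begin{proof}
Suppose that one of the inequalities fails along a sequence with
$r\sqrt\lambda\to\infty$. Dirichlet and Neumann eigenvalues, area and
perimeter are continuous under Hausdorff convergence of convex domains to a
convex domain. After a small change of $\lambda$ and then of $\Omega$, we may
thus assume that the boundaries are smooth and that $\lambda$ is not an
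eigenvalue. Scale so that $r=1$; then $h\to0$. Use the position
\eqref{eq:graph}, with $\gamma(0)=0$.

For $0<\theta<2\pi$, put $\Theta(e^{\ii\theta})=\theta$ in the Dirichlet case
and $\Theta(e^{\ii\theta})=2\pi-\theta$ in the Neumann case. Set
$\Theta(1)=0$. By Theorem~\ref{thm:phases}, we reach a contradiction once we
show that, along a subsequence,
\begin{equation}\label{eq:goal}
 \liminf\frac{2\pi h}{P}\Tr\Theta(U)\geq\pi .
\end{equation}

\medskip\noindent\emph{Step 1: a basis indexed by lines.}
Divide $(-1,1)$ into intervals $J$ of length $\rho=2/\lceil h^{-1/2}\rceil$,
and let
\[
 \psi_{J,\pm}(\vartheta)=\Bigl(\frac{2\pi|\sin\vartheta|}{\rho}\Bigr)^{1/2}
 \one_{\{\cos\vartheta\in J,\ \pm\sin\vartheta>0\}} .
\]
By Fourier expansion in $\cos\vartheta$, the vectors $M(-x)\psi_{J,\pm}$ with
$x\in(2\pi h/\rho)\Z$ form an orthonormal basis of $\ell^2(\Z)$. Given a
nonhorizontal line $\ell=(p,\theta)$, let $x_\ell$ be the grid point nearest
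to its intersection with the real axis. Let $\psi_\ell$ be the function
$\psi_{J,\pm}$ whose support contains $\theta$, and put
\[
 v_\ell=\Pi M(-x_\ell)\psi_\ell .
\]
Each basis vector corresponds to a set of lines of measure $2\pi h$. Hence
\begin{equation}\label{eq:trace}
 2\pi h\Tr\Theta(U)=\int\ip{\Theta(U)v_\ell}{v_\ell}\,\dd\ell ,
\end{equation}
and the integrand is nonnegative.

The function $\psi_\ell$ has total variation $O(\rho^{-1/2})$, so
$\norm{\one_{\{|X|>\delta\}}\psi_\ell}^2=O(h/(\rho\delta))\to0$. Thus
$\psi_\ell$ concentrates on $(0,\theta)$. Suppose that
\begin{equation}\label{eq:mixing}
 \norm{v_\ell}\to1,\qquad
 \ip{U^{-n}v_\ell}{v_\ell}\to0\quad\text{for every }n\geq1 .
\end{equation}
Then the spectral measures of $v_\ell$ converge weakly to the uniform
probability measure on the circle. The function $\Theta$ is bounded and has
one discontinuity, so the integrand in \eqref{eq:trace} tends to $\pi$.

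\medskip\noindent\emph{Step 2: bounded diameters.}
If $D$ is bounded, we may assume that $\Omega$ converges to a bounded convex
domain $K$ with $0\in\partial K$. The perimeters and the arclength
parametrizations converge as well. The lines that meet $K$ and have $0$ on
their right have total measure $\lim P$. For almost every such $\ell$, the
lines $\ell_m=\cB^m\ell$ of the billiard in $K$ avoid the corners and the
point $0$. By Poincar\'e recurrence their chord lengths do not tend to zero.
By Theorem~\ref{thm:periodic} we may also assume that $\ell_m\neq\ell$ for all
$m\geq1$.

Let a point move counterclockwise on $\partial K$, starting from $0$. It stays
strictly to the right of $\ell_0$ until it reaches the exit point of $\ell_0$.
It then stays strictly to the right of $\ell_1$ until it reaches the exit
point of $\ell_1$, and so on. In $n$ full turns it passes a finite number
$m(n)\geq1$ of these exit points.

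Let $v$ solve \eqref{eq:transport} with $v(0)=v_\ell$. By the first assertion
of Lemma~\ref{lem:free}, $\norm{v_\ell}\to1$ and $\tilde v(0)$ concentrates on
$\ell$. Applying Remark~\ref{rem:free} and Lemma~\ref{lem:reflection} in turn,
we find that $\tilde v(nP)$ concentrates on $\ell_{m(n)}\neq\ell$. Therefore
\[
 \ip{U^{-n}v_\ell}{v_\ell}=\ip{\tilde v(nP)}{\tilde v(0)}\to0 .
\]
This is \eqref{eq:mixing}, and Fatou's lemma gives \eqref{eq:goal}.

\medskip\noindent\emph{Step 3: unbounded diameters.}
If $D\to\infty$, then $P/D\to2$, because $w\leq2\pi$. Along a subsequence, the
profiles $a(tD)$ and $b(tD)$ converge locally uniformly on $(0,1)$ to
functions $a_*(t)$ and $b_*(t)$. Each domain contains a unit disk, so
concavity gives $b_*-a_*>0$.

Fix $t\in(0,1)$ and $\theta\in(-\pi,0)$ with $\theta\neq-\pi/2$. Let $\ell$ be
the line through $tD$ with direction $\theta$, and translate the plane by
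$-x_\ell$. The translated domains lie in $\{|y|\leq2\pi\}$ and converge
locally to the strip $\{a_*(t)<y<b_*(t)\}$. The starting point
$\gamma(0)=-x_\ell$ is far to the right of the downward line $(0,\theta)$. As
before, $\norm{v_\ell}\to1$, and $\tilde v(0)=\psi_\ell+o(1)$ concentrates on
$(0,\theta)$.

In each turn there is one reflection at the lower side of the strip and one at
its upper side. Remove fixed small neighbourhoods of these reflection points.
On each remaining arc the current line $\ell'$ satisfies
$p_{\ell'}(\gamma)\geq\delta(1+|\gamma|)$ for some $\delta>0$. On bounded sets
this follows from local convergence. Far away it holds because $\ell'$ is not
horizontal and $|\im\gamma|\leq2\pi$. Remark~\ref{rem:free} and
Lemma~\ref{lem:reflection} show that $\tilde v(nP)$ concentrates on the line
$(0,\theta)$ shifted horizontally by
\[
 2n\bigl(b_*(t)-a_*(t)\bigr)\cot|\theta|\neq0 .
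\]
Thus \eqref{eq:mixing} holds again. On the lines under consideration
$\dd\ell=D|\sin\theta|\,\dd t\,\dd\theta$, and their total measure is $2D$.
Fatou's lemma in $(t,\theta)$ gives \eqref{eq:goal}.
\end{proof}

\begin{corollary}[Individual Dirichlet eigenvalues]\label{cor:individual}
If $\Omega$ is convex and $2\pi kr^2\geq C_\varepsilon^2V$, then
\[
 \lambda_k\geq W_k+(1-\varepsilon)\frac PV\sqrt{W_k}.
\]
\end{corollary}

\begin{proof}
The Li--Yau bound $\lambda_k\geq2\pi k/V$ shows that
Theorem~\ref{thm:counting} applies at $\lambda=\lambda_k$. Since
$N^D(\lambda_k)\geq k$, we obtain
$\lambda_k\geq W_k+(1-\varepsilon)(P/V)\sqrt{\lambda_k}$. In particular
$\lambda_k\geq W_k$, and the claim follows.
\end{proof}

\subsection{Domains a bounded number of wavelengths wide}

The remaining domains are far from optimal, as an elementary bracketing
argument shows.

\begin{lemma}[Thin domains]\label{lem:thin}
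For every $C_0$ there are $c>0$ and $\Lambda<\infty$ such that, if $\Omega$ is
convex, $r\sqrt\lambda\leq C_0$ and $V\lambda\geq\Lambda$, then
\[
 N^D(\lambda)\leq(1-c)\frac{V\lambda}{4\pi},\qquad
 N^N(\lambda)\geq(1+c)\frac{V\lambda}{4\pi}.
\]
\end{lemma}

\begin{proof}
Scale so that $\lambda=1$. Then $w\leq2\pi C_0$, and $D\to\infty$ as
$V\to\infty$. Put
\[
 f(d)=\sum_{n\geq1}\bigl(1-(\pi n/d)^2\bigr)_+^{1/2}.
\]
Comparison with an integral gives $f(d)<d/4<1+f(d)$, and $f=0$ on $(0,\pi]$.
By compactness there is $c\in(0,1/4)$ such that, for $0<d\leq4\pi C_0$,
\[
 f(d)\leq(1-4c)\frac d4,\qquad 1+f(d)\geq(1+4c)\frac d4+c .
\]
Consider a rectangle of length $L$ and height $d$. With Dirichlet conditions
on its horizontal sides and Neumann conditions on its vertical sides, it has
at most $Lf(d)/\pi+d/\pi$ eigenvalues in $[0,1]$. With the conditions
interchanged, it has at least $L(1+f(d))/\pi-1-d/\pi$ eigenvalues in $[0,1)$.
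For $L\geq L_0(C_0)$, these numbers are at most $(1-3c)Ld/(4\pi)$ and at least
$(1+3c)Ld/(4\pi)$, respectively.

Fix $\delta>0$. On $[\delta D,(1-\delta)D]$, convexity gives
\[
 |a'|+|b'|+\frac{|b'-a'|}{b-a}=O\Bigl(\frac1{\delta D}\Bigr).
\]
Cut this part of $\Omega$ vertically into pieces with lengths between $2L_0$
and $4L_0$. If $d$ is the mean height of a piece, the map
$(x,y)\mapsto(x,d(y-a)/(b-a))$ takes it onto a rectangle of the same area. Its
derivative is $I+o(1)$ uniformly as $D\to\infty$, so it changes eigenvalues by
factors $1+o(1)$.

For $N^D$, impose Neumann conditions on the cuts, and compare each of the two
end pieces with a $\delta D\times w$ rectangle containing it. For $N^N$,
impose Dirichlet conditions on the cuts and discard the end pieces. Since
$Dw\leq2V$, we find
\[
 N^D(1)\leq\bigl(1-3c+4\delta+o(1)\bigr)\frac V{4\pi},\qquad
 N^N(1)\geq\bigl((1+3c)(1-4\delta)-o(1)\bigr)\frac V{4\pi}.
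\]
The choice $\delta=c/8$ completes the proof.
\end{proof}

\subsection{Extremal eigenvalues and optimal shapes}

\begin{theorem}[Asymptotic optimality of the disk]\label{thm:optimal}
The asymptotic formulas \eqref{eq:main} hold. Moreover, let $\Omega_k$ be
convex domains of area one such that either
\[
 \lambda_k(\Omega_k)\leq4\pi\bigl(k+\sqrt k+o(\sqrt k)\bigr)
 \qquad\text{or}\qquad
 \mu_k(\Omega_k)\geq4\pi\bigl(k-\sqrt k-o(\sqrt k)\bigr).
\]
Then, after translations, $\Omega_k$ converges in the Hausdorff distance to
the disk of area one. In particular, this holds for the minimizers of
$\lambda_k$ and for the maximizers of $\mu_k$ among convex domains of area
one.
\end{theorem}

\begin{proof}
Let $\Omega_k$ be such a sequence, with inradii $r_k$ and perimeters $P_k$.
By the isoperimetric inequality, $I_k=P_k/(2\sqrt\pi)\geq1$.

In the Dirichlet case put $\lambda=\lambda_k(\Omega_k)$. Then
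$\lambda\geq2\pi k\to\infty$ and
$N^D(\lambda)\geq k\geq(1-o(1))\lambda/(4\pi)$. Lemma~\ref{lem:thin} forces
$r_k\sqrt\lambda\to\infty$, and Theorem~\ref{thm:counting} gives
\begin{equation}\label{eq:finalD}
 \frac{\lambda_k(\Omega_k)}{4\pi}\geq k+(1-o(1))I_k\sqrt k .
\end{equation}
In the Neumann case put $\lambda=\mu_k(\Omega_k)$. Then
$N^N(\lambda)\leq k\leq(1+o(1))\lambda/(4\pi)$, and the same two results give
\begin{equation}\label{eq:finalN}
 \frac{\mu_k(\Omega_k)}{4\pi}\leq k-(1-o(1))I_k\sqrt k .
\end{equation}
In either case the hypothesis now implies $I_k\to1$. By Bonnesen's inequality,
the circumradius and the inradius of $\Omega_k$ differ by $o(1)$, which proves
the convergence.

The two-term Weyl law holds for the disk~\cite{Ivrii}. The disk of area one
therefore has $\lambda_k=4\pi(k+\sqrt k+o(\sqrt k))$ and
$\mu_k=4\pi(k-\sqrt k+o(\sqrt k))$. Any sequence of convex domains that does
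at least as well as the disk satisfies \eqref{eq:finalD} or
\eqref{eq:finalN}, and so gains at most $o(\sqrt k)$ over it. This proves
\eqref{eq:main}.
\end{proof}

\section{Relation to Existing Results}\label{sec:comparison}

\subsection{Li--Yau and Wang--Xie: bounds in terms of the area}

The estimates of~\cite{LiYau,WangXie} have the form $V\lambda_k\geq4\pi ck$
with $c<1$. They hold for every index and every open set of finite measure.
Theorem~\ref{thm:optimal} gives
\[
 V\lambda_k\geq4\pi\bigl(k+(1-\varepsilon)\sqrt k\bigr)
\]
for all convex domains and all $k\geq k_0(\varepsilon)$. The class of domains
is much smaller, but neither coefficient can be increased and the threshold
does not depend on the domain. Colbois and El Soufi~\cite{CES} showed that
P\'olya's conjecture is equivalent to the first-order asymptotics of the
extremal eigenvalues over all domains. Formula \eqref{eq:main} gives the next
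order in the convex planar class.

\subsection{Tang--Wang and Baur: the size of the phase remainder}

The transport \eqref{eq:transport} and its relation to the spectrum are due to
Tang--Wang~\cite{TWD,TWN} and Baur~\cite{Baur}. P\'olya's inequalities follow
from the positivity of the phase sums. Theorem~\ref{thm:counting} shows that
these sums are at least $(1-o(1))P\sqrt\lambda/2$. The passage from rarity of
periodic points to equidistribution of eigenphases is a known semiclassical
principle; for scattering matrices see Gell-Redman, Hassell and
Zelditch~\cite{GHZ}. What is needed here in addition is propagation for a
varying boundary without curvature bounds.

\subsection{Ivrii's conjecture: smooth and convex boundaries}

For smooth planar billiards, period three was treated by
Rychlik~\cite{Rychlik}, period four by Glutsyuk and Kudryashov~\cite{GK}, and
all periods in~\cite{IvriiPlane}. The idea of replacing a set of periodic
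trajectories of positive measure by an analytic billiard with an open set of
them appears in~\cite{GK}, for sufficiently smooth boundaries. In
Section~\ref{sec:periodic} the derivatives required for such a replacement are
not assumed; they are produced by the closing condition.
Theorem~\ref{thm:periodic} uses the smooth theorem and does not give a new
proof of it.

\subsection{Antunes--Freitas and Frank--Larson: optimal shapes}

Under an area constraint, optimal rectangles converge to the square for both
boundary conditions~\cite{AF,BBG}. Those proofs count lattice points. Under a
perimeter constraint, Bucur and Freitas~\cite{BF} proved that planar Dirichlet
minimizers converge to the disk; there the leading Weyl term already
distinguishes the shapes.

For convex domains of fixed volume, Larson~\cite{Larson} and
Frank--Larson~\cite{FL25,FL26} studied the Riesz means
$\sum_j(\lambda-\lambda_j)_+^{\,p}$. Their results include uniform two-term
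asymptotics for every $p>0$, and convergence of the optimizers to a ball when
$p$ exceeds a critical exponent. Individual eigenvalues correspond to the
endpoint $p=0$, where periodic trajectories can contribute at the order of the
perimeter term. Their asymptotics also show that the coefficient $P/(4\pi)$ in
\eqref{eq:two-term} cannot be increased for any convex domain.

\subsection{Scope of the comparison}

The estimates of Jiang--Lin~\cite{JL} and He--Jiang--Lin--Wang~\cite{HJLW}
apply in all dimensions, and several of them have explicit constants. Our
thresholds come from compactness and from a qualitative statement about
measure zero, so we obtain no numerical value for $C_\varepsilon$ and no rate
in Theorem~\ref{thm:optimal}. Theorem~\ref{thm:counting} is one-sided: it
contains the half of the two-term law that points in the direction of
P\'olya's inequalities. Finally, our results rest on
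Theorems~\ref{thm:phases} and~\ref{thm:smooth}, which are quoted from recent
preprints.

\section{Conclusions and Further Directions}\label{sec:conclusions}

Among convex planar domains of given area, the disk is asymptotically optimal
for the individual Dirichlet and Neumann eigenvalues, and it is the only limit
of optimizers. The proof combines a dynamical theorem valid for every convex
curve with a semiclassical analysis in which the curve may depend on the
energy.

Several questions remain. The first is whether \eqref{eq:main} holds among all
simply connected planar domains. The phase identities remain available there,
but a boundary that oscillates at the scale of the wavelength need not reflect
rays by the billiard law, so Lemma~\ref{lem:reflection} would have to be
replaced. A second question is the size of the error in \eqref{eq:main}. An
answer along the present lines would require a quantitative bound for nearly
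periodic trajectories, uniform over convex curves. In higher dimensions we
know no substitute for either of the quoted theorems. P\'olya's conjecture for
arbitrary domains is not resolved by this paper.

\begin{thebibliography}{99}
\small

\bibitem{AF} P.~R.~S. Antunes and P.~Freitas, Optimal spectral rectangles and
lattice ellipses, \emph{Proc. R. Soc. A} \textbf{469} (2013), 20120492.

\bibitem{Baur} M.~Baur, Exact Weyl formula for rectifiable Jordan domains,
arXiv:2612.01944 (2026).

\bibitem{BBG} M.~van den Berg, D.~Bucur and K.~Gittins, Maximising Neumann
eigenvalues on rectangles, \emph{Bull. Lond. Math. Soc.} \textbf{48} (2016),
877--894.

\bibitem{BornWolf} M.~Born and E.~Wolf, \emph{Principles of Optics}, 7th ed.,
Cambridge University Press, 1999.

\bibitem{BF} D.~Bucur and P.~Freitas, Asymptotic behaviour of optimal spectral
planar domains with fixed perimeter, \emph{J. Math. Phys.} \textbf{54} (2013),
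053504.

\bibitem{CES} B.~Colbois and A.~El Soufi, Extremal eigenvalues of the
Laplacian on Euclidean domains and closed surfaces, \emph{Math. Z.}
\textbf{278} (2014), 529--546.

\bibitem{Federer} H.~Federer, \emph{Geometric Measure Theory}, Springer, 1969.

\bibitem{FL25} R.~L. Frank and S.~Larson, Riesz means asymptotics for
Dirichlet and Neumann Laplacians on Lipschitz domains, \emph{Invent. Math.}
\textbf{241} (2025).

\bibitem{FL26} R.~L. Frank and S.~Larson, Semiclassical inequalities for
Dirichlet and Neumann Laplacians on convex domains, \emph{Comm. Pure Appl.
Math.} (2026).

\bibitem{GHZ} J.~Gell-Redman, A.~Hassell and S.~Zelditch, Equidistribution of
phase shifts in semiclassical potential scattering, \emph{J. Lond. Math. Soc.}
\textbf{91} (2015), 159--179.

\bibitem{GK} A.~Glutsyuk and Yu.~Kudryashov, No planar billiard possesses an
open set of quadrilateral trajectories, \emph{J. Mod. Dyn.} \textbf{6} (2012),
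287--326.

\bibitem{HJLW} X.~He, R.~Jiang, F.~Lin and Z.~Wang, New qualitative and
quantitative estimates for Neumann eigenvalues toward P\'olya's conjecture,
arXiv:2610.19455 (2026).

\bibitem{Ivrii} V.~Ya. Ivrii, Second term of the spectral asymptotic expansion
of the Laplace--Beltrami operator on manifolds with boundary, \emph{Funct.
Anal. Appl.} \textbf{14} (1980), 98--106.

\bibitem{IvriiPlane} \emph{Ivrii's conjecture and the two-term Weyl law in the
plane}, preprint, arXiv:2612.30032 (2026).

\bibitem{Jarai} A.~J\'arai, \emph{Regularity Properties of Functional
Equations in Several Variables}, Springer, 2005.

\bibitem{JL} R.~Jiang and F.~Lin, P\'olya's conjecture up to $\epsilon$-loss
and quantitative estimates for the remainder of Weyl's law, arXiv:2507.04307
(2025).

\bibitem{Larson} S.~Larson, Asymptotic shape optimization for Riesz means of
the Dirichlet Laplacian over convex domains, \emph{J. Spectr. Theory}
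\textbf{9} (2019), 857--895.

\bibitem{LiYau} P.~Li and S.-T. Yau, On the Schr\"odinger equation and the
eigenvalue problem, \emph{Comm. Math. Phys.} \textbf{88} (1983), 309--318.

\bibitem{Polya} G.~P\'olya, On the eigenvalues of vibrating membranes,
\emph{Proc. London Math. Soc.} \textbf{11} (1961), 419--433.

\bibitem{Rychlik} M.~R. Rychlik, Periodic points of the billiard ball map in a
convex domain, \emph{J. Differential Geom.} \textbf{30} (1989), 191--205.

\bibitem{TWD} Q.~Tang and Z.~Wang, Strict Dirichlet P\'olya inequality for
simply connected planar domains, arXiv:2610.13139 (2026).

\bibitem{TWN} Q.~Tang and Z.~Wang, Strict Neumann P\'olya inequality for
simply connected planar Lipschitz domains, arXiv:2612.14211 (2026).

\bibitem{WangXie} Y.~Wang and H.~Xie, Toward P\'olya's conjecture: improving
the individual Li--Yau bound via energy orthogonality, arXiv:2609.17219
(2026).

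\end{thebibliography}
\end{document}
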